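\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\KK{\mathbb{K}}
\newcommand\FF{\mathbb{F}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Mm{\mathcal M}
\newcommand\Nn{\mathcal N}
\newcommand\End{\operatorname{End}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Out{\operatorname{Out}}
\newcommand\GL{\operatorname{GL}}
\newcommand\St{\operatorname{St}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\numberwithin{equation}{section}

\title{An infinite finitely presented simple periodic group}
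\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Burnside problem; Kurosh problem; simple group; groupoid algebra; finite presentation}
\subjclass[2020]{20F50 (Primary); 20E32, 16S15, 22A22, 19C20 (Secondary)}

\begin{document}

\begin{abstract}
Let $\KK$ be a prime field. We construct an infinite-dimensional, finitely presented $\KK$-algebra
$R$ such that every square matrix over $R$ is algebraic over $\KK$. The algebra $R$ contains the
Steinberg algebra of a tail-equivalence groupoid. We prove a Cuntz-Krieger uniqueness theorem for
this inclusion and conclude that $R$ is central simple. When $\KK = \FF_2$, we deduce that
$\GL_4(R)$ is an infinite, finitely presented, simple group in which every element has finite
order.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A group is \emph{periodic} if each of its elements has finite order, and an algebra over a field is
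\emph{algebraic} if each of its elements is a root of a nonzero polynomial. In 1902 Burnside asked
whether a finitely generated periodic group must be finite, and in 1941 Kurosh asked whether a
finitely generated algebraic algebra must be finite-dimensional. Golod gave negative answers to both
questions in 1964 \cite{Golod}.

Two stronger forms of these problems have attracted particular attention. The first asks for
\emph{simple} counterexamples. Ol'shanskii's Tarski monsters are infinite, finitely generated,
simple and periodic \cite{Olshanskii}, and Nekrashevych found groups of intermediate growth with
the same properties \cite{Nekrashevych}. Among algebras, primitive counterexamples have been known
for some time (see \cite{BSS}), and a recent preprint of OpenAI gives a division ring that is
finitely generated, algebraic and infinite-dimensional over its centre \cite{OpenAIKurosh}.

The second asks for \emph{finitely presented} counterexamples. The usual constructions deal with the
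elements one at a time, and so impose infinitely many relations. Ivanov-Pogodaev and Kanel-Belov
overcame this difficulty for semigroups \cite{IK}. The problems for groups and algebras were solved
only in September 2026, when OpenAI constructed an infinite finitely presented periodic group and an
infinite-dimensional finitely presented nil algebra over $\FF_2$ \cite{OpenAIPeriodic}. This leaves
the question of whether a counterexample can be both simple and finitely presented. One cannot just
pass to a simple quotient, which may be finite or may need infinitely many relations. Indeed, the
only simple quotient of the unitisation of a nil algebra is the ground field.

Groupoids provide an effective way to prove that an algebra is simple. For a Hausdorff ample
groupoid $G$, Steinberg \cite{Steinberg} and Clark, Farthing, Sims and Tomforde \cite{CFST}
introduced the algebra $A(G)$ spanned by the characteristic functions of compact open bisections.
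The Cuntz-Krieger uniqueness theorem of \cite{CFST} says that, if the units with trivial isotropy
are dense, then every nonzero ideal of $A(G)$ contains the characteristic function of a nonempty
compact open set of units. The idea of its proof is that an arbitrary element becomes very simple
when it is cut down on both sides by sufficiently small compact open sets.

Our proof of simplicity has a similar form. We answer the question above, for both groups and algebras. For each prime field
$\KK$ we construct a tail-equivalence groupoid $G$ and a $\KK$-algebra $R$ such that:
\begin{enumerate}
\item $R$ is finitely presented and contains $A(G)$, so it is infinite-dimensional
    (Theorem~\ref{thm:construction});
\item $M_d(R)$ is algebraic for every $d$ (Proposition~\ref{prop:algebraic});
\item the Cuntz-Krieger uniqueness theorem extends from $A(G)$ to $R$, and $R$ is central simple
    (Theorem~\ref{thm:uniqueness} and Corollary~\ref{cor:simple}); and
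\item if $\KK = \FF_2$, then $\GL_4(R)$ is an infinite, finitely presented, simple, periodic group
    with Kazhdan's property~(T) (Theorem~\ref{thm:group}).
\end{enumerate}

The algebra $R$ is the first term of a sequence of finitely presented algebras with $R_k \cong
M_{n_k}(R_{k+1})$. Cutting down by cylinder sets of length $k$ extracts matrix entries in $R_k$,
and for large $k$ these entries have degree at most two in the generators. We know the elements of
degree two well enough to prove simplicity. For algebraicity, we give the $k$th presentation two
special generators, called doors, whose entries are chosen to make the $k$th element of a list block
triangular. The relations force the doors to have these entries by describing the computation that
finds them.

The closest earlier result is that of \cite{OpenAIPeriodic}, on which our proofs do not depend.
Several of our ingredients have their own history. Hierarchies in which each level runs a program
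that enforces the rules of the next are due to G\'acs \cite{Gacs} and to Durand, Romashchenko and
Shen \cite{DRS}, and the exponential compression of one system of operator relations into another
is in the spirit of \cite{MIP}. Computation tables are used as in \cite{Cook}. Treating the elements
one at a time by a dimension count goes back to \cite{Golod}; see also \cite{LS}. The passage from
rings to finitely presented groups rests on a theorem of Krsti\'c and McCool about Steinberg groups
\cite{KM}; see \cite{Khanh} for Steinberg groups over a Leavitt algebra.

\section{Preliminaries}\label{sec:prelims}

\begin{notation}
Throughout, $\KK$ is $\QQ$ or $\FF_p$, and algebras are associative and unital. Integer matrices and
polynomials are read over $\KK$. The \emph{degree} of a matrix over a free algebra is the largest
degree of an entry. A \emph{quadratic presentation} is a finite presentation whose relators have
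integer coefficients and degree at most two.
\end{notation}

Let $B_0, B_1, \dots$ be finite sets, each with at least two elements. For $\mu,\nu \in B_0 \times
\dots \times B_{k-1}$, let
\[\textstyle
    Z(\mu,\nu) := \{(\mu x, \nu x) : x \in \prod_{j \ge k} B_j\}
    \quad\text{and}\quad Z(\mu) := Z(\mu,\mu).
\]
The union of these sets is the \emph{tail-equivalence groupoid} $G$, and they form a basis of
compact open bisections for it. The algebra $A(G)$ consists of the locally constant, compactly
supported functions $G \to \KK$ under convolution. For fixed $k$ the functions $1_{Z(\mu,\nu)}$ are
matrix units. So $A(G)$ is the direct limit of the algebras $M_{N_k}(\KK)$, where $N_k =
\prod_{j<k}|B_j|$, under the maps $a \mapsto a \otimes 1$. For this groupoid, the cutting-down
argument of \cite[Theorem~5.1]{CFST} works over any field: if $f = \sum_{\mu,\nu} f_{\mu\nu}
1_{Z(\mu,\nu)}$, then
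\begin{equation}\label{eq:cutdown}
    1_{Z(\mu)} \, f \, 1_{Z(\nu,\mu)} = f_{\mu\nu} 1_{Z(\mu)}.
\end{equation}
Each $1_{Z(\mu)}$ generates $A(G)$ as an ideal, so $A(G)$ is simple.

We next describe some short presentations of large matrix algebras. Let $Q_t$ be the vector space
with basis $\ket{0}, \dots, \ket{2^t-1}$, and write $\ket{i}\bra{j}$ for the matrix units. For $t
\le t'$ we regard $\End(Q_t)$ as a corner of $\End(Q_{t'})$. For $1 \le l \le t$, let $b_l$ send
$\ket{i}$ to $\ket{i + 2^{l-1}}$ if the $l$th binary digit of $i$ is $0$, and to zero otherwise. A
star denotes the transpose. Since $\End(Q_t) \cong M_2(\KK)^{\otimes t}$, this algebra is presented
by the relations
\begin{equation}\label{eq:bits}
\begin{gathered}
    b_l^2 = (b_l^*)^2 = 0, \qquad b_l b_l^* + b_l^* b_l = 1,\\
    b_l \text{ and } b_l^* \text{ commute with } b_m \text{ and } b_m^* \text{ for } l \ne m.
\end{gathered}
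\end{equation}

A \emph{gate} is a new generator together with one relation equating it to the product, sum or
difference of two earlier generators. Adding gates does not change the algebra presented. Each
matrix unit of $\End(Q_t)$ can be built from the $b_l$ and $b_l^*$ with at most $2t$ gates. Some
long sums can also be built with few gates. For example, starting from $g = \ket{0}\bra{0}$, the
\emph{doubling steps}
\begin{equation}\label{eq:doubling}
    g \mapsto g + b_l g b_l^* \qquad (l = 1, \dots, t)
\end{equation}
produce $\sum_{i<2^t}\ket{i}\bra{i}$.

By a \emph{machine} we mean a deterministic Turing machine with one tape, whose cells are numbered
$0, 1, \dots$ and whose symbols include $0$, $1$, $-1$ and a blank. A machine $\Nn$ can be viewed in
the usual way as a cellular automaton with a local rule $f : \Sigma^3 \to \Sigma$, where $\Sigma$
consists of the tape symbols and the pairs (state, tape symbol), and where halting configurations
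are fixed. For $c \in \Sigma$, let $\varepsilon(c)$ be the tape symbol in $c$ if this is $\pm1$, and
$0$ otherwise.

\begin{dfn}\label{dfn:out}
Let $\Nn$ be a machine, let $v \ge 48$, and let $w$ be an input word of length at most $v$. Put $u
:= 2v$ and $s := v^3$. Run the cellular automaton with input $w$ on a cyclic tape of $2^s$ cells,
and let $\theta(i,\tau) \in \Sigma$ be the content of cell $i$ at time $\tau$, for $0 \le i,\tau <
2^s$. We define $\Out(\Nn,w,v) \in \End(Q_u)$ to be the matrix whose $(i,j)$ entry is
\[
    \sum_{0 \le n < 2^{v^2}} 2^n\, \varepsilon\big(\theta(i + 2^u j + 4^u n,\; 2^s-1)\big).
\]
\end{dfn}

This matrix is defined whether or not $\Nn$ halts. If $\Nn$ halts within $2^{s-1}$ steps, then
$\Out(\Nn,w,v)$ is read from its final tape. When we say that a machine \emph{outputs} an integer
matrix, we mean that it halts with the signed binary digits of the entries in the cells just
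described and with no other symbols $\pm1$ on the tape.

\begin{lemma}\label{lem:table}
Let $\Nn$, $w$, $v$ and $s$ be as in Definition~\ref{dfn:out}. The relations \eqref{eq:bits} extend
to a quadratic presentation of $\End(Q_{2s})$ in which one of the generators represents
$\Out(\Nn,w,v)$. There is an algorithm which, given $(\Nn,w,v)$, writes down this presentation in
time $v^{O(1)}$, and another which writes down integer matrices representing its generators in time
$2^{O(s)}$. The implied constants depend only on $\Nn$.
\end{lemma}
\begin{proof}
Think of the basis vector $\ket{i + 2^s\tau}$ as cell $i$ at time $\tau$. The operators
\[
    U := b_s^* \cdots b_1^* + \sum_{l=1}^{s} b_l b_{l-1}^* \cdots b_1^*
    \quad\text{and}\quad
    T := \sum_{l=s+1}^{2s} b_l b_{l-1}^* \cdots b_{s+1}^*
\]
increase $i$ and $\tau$ by one, respectively; $U$ does so cyclically, and $T$ annihilates the
vectors with $\tau = 2^s-1$. For $c \in \Sigma$, let $H_c^0$ be the diagonal projection onto the
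vectors with $\tau = 0$ and $\theta(i,0) = c$. If $c$ is not the blank, this is a sum of at most $v$
matrix units. The sum of all the $H^0_c$ is $\prod_{l>s} b_l^*b_l$. So we can build $U$, $U^*$, $T$,
$T^*$ and the $H_c^0$ with $v^{O(1)}$ gates. Now adjoin generators $H_c$, for $c \in \Sigma$, and
relations
\begin{equation}\label{eq:table}
    H_c = H_c^0 + \sum_{f(c_-,c_0,c_+) = c} T\,(U H_{c_-} U^*)\, H_{c_0}\, (U^* H_{c_+} U)\, T^*,
\end{equation}
using further gates to make these relations quadratic. Call the resulting algebra $A$.

The diagonal projections $\overline{H}_c \in \End(Q_{2s})$ onto the sets $\theta^{-1}(c)$
satisfy~\eqref{eq:table}. So to see that $A \cong \End(Q_{2s})$ it suffices to show that $H_c =
\overline{H}_c$ in $A$. Let $P_\tau$ be the diagonal projection onto the times $\tau, \tau+1,
\dots$, and suppose that $H_c - \overline{H}_c \in P_\tau A P_\tau$ for all $c$. This is true for
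$\tau = 0$. The operators $U$, $U^*$ and $\overline{H}_c$ commute with $P_\tau$, and $TP_\tau =
P_{\tau+1}T$. So subtracting the two instances of~\eqref{eq:table} gives $H_c - \overline{H}_c \in
P_{\tau+1} A P_{\tau+1}$. Since $P_{2^s} = 0$, induction gives $H_c = \overline{H}_c$.

Let $\xi_{ijn}$ be the basis vector for cell $i + 2^uj + 4^un$ at time $2^s-1$. Then
\[
    \Out(\Nn,w,v) = \Big(\sum_{i,j,n} 2^n \ket{i}\bra{\xi_{ijn}}\Big)
        \Big(\sum_c \varepsilon(c) H_c\Big)
        \Big(\sum_{i,j,n} \ket{\xi_{ijn}}\bra{j}\Big).
\]
Each outer factor is obtained from a matrix unit in $2u + v^2$ steps, one for each binary digit of
$i$, $j$ and $n$. Each step has the form $g \mapsto g + \lambda y g z$, where $y$ is $1$ or some
$b_l$, where $z$ is $1$ or some $b_l^*$, and where $\lambda$ is $1$ or $2^{2^m}$ with $m < v^2$.
These scalars are built by repeated squaring. So $v^{O(1)}$ more gates produce $\Out(\Nn,w,v)$.

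Finally, $\theta$ can be computed by direct simulation, and every generator is represented by a
matrix whose entries have $O(2^{s})$ binary digits. So all these matrices can be computed in time
$2^{O(s)}$.
\end{proof}

\section{Construction of the algebra}\label{sec:construction}

We first describe a single level of the construction. It is a presentation of length polynomial in
$v$ for a matrix algebra over an algebra with $2^v-1$ generators.

\begin{dfn}\label{dfn:presentation}
Let $\Nn$ be a machine, let $v \ge 48$, and let $w$ be a word of length less than $v$. Put $u :=
2v$, $s := v^3$, $C := \Out(\Nn,w0,v)$ and $D := \Out(\Nn,w1,v)$. Let $V := V_0 \oplus \dots \oplus
V_{14}$, where
\[
    V_j := \begin{cases}
        Q_{2s} & \text{if } j \in \{0,7,14\},\\
        Q_u    & \text{if } j \in \{3,4,10,11\},\\
        Q_0    & \text{otherwise.}
    \end{cases}
\]
Let $\iota_{i,j} : V_j \to V_i$ be the sum of the $\ket{n}\bra{n}$ over $n < \min(\dim V_i, \dim
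V_j)$. For $i,j < 2^v$, write $\ket{i,j} := \ket{i + 2^vj}$.

We define a quadratic presentation $\Pi(\Nn,w,v)$. Each generator $g$ has a \emph{source} $j$, a
\emph{range} $i$, and a \emph{value} in $\Hom(V_j,V_i) \otimes \KK\langle x_1, \dots,
x_{2^v-1}\rangle$. We write $g : j \to i$, and say that $g$ is \emph{at $j$} if $i = j$. We put $x_0
:= 1$. Generators at different indices may share a name when the context distinguishes them.
\begin{enumerate}\renewcommand{\theenumi}{R\arabic{enumi}}
\item\label{it:blocks} There are orthogonal idempotents $e_0, \dots, e_{14}$ with sum $1$, where
    $e_j$ is at $j$ and has value $1_{V_j}$. Every generator $g : j \to i$ satisfies $e_ig = g =
    ge_j$. At each $j$ we take the generators and relations \eqref{eq:bits} for $V_j$, with $e_j$ in
    place of $1$, and gates at $j$ that build a generator $p_j$ with value $\ket{0}\bra{0}$. (If
    $V_j = Q_0$, then $p_j = e_j$.) At each of $0$, $7$ and $14$ we apply Lemma~\ref{lem:table}
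    twice to obtain generators $C$ and $D$ with those values.

\item\label{it:links} For $0 \le j < 14$ with $j \notin \{3,10\}$, there are generators $\ell_j : j
    \to j+1$ and $\ell_j^* : j+1 \to j$, both with value $\ket{0}\bra{0}$. They satisfy
    \[
        \ell_j^*\ell_j = p_j, \quad \ell_j\ell_j^* = p_{j+1}, \quad \ell_jp_j = \ell_j,
        \quad p_j\ell_j^* = \ell_j^*.
    \]

\item\label{it:doors} For $h \in \{1,2\}$, put $\alpha := 7h-7$ and $\omega := 7h$. There is a
    generator $J_h : \alpha \to \omega$ with value $\iota_{\omega,\alpha}$, satisfying $b_lJ_h =
    J_hb_l$ and $b_l^*J_h = J_hb_l^*$ for all $l$. Using gates, form the products
    \begin{gather*}
        \ell_{\omega-1}\ell_{\omega-2}\ell_{\omega-3}, \qquad
        J_h\ell_\alpha^*\ell_{\alpha+1}^*\ell_{\alpha+2}^*,\\
        \ell_{\omega-3}^*\ell_{\omega-2}^*\ell_{\omega-1}^*J_h, \qquad
        \ell_{\alpha+2}\ell_{\alpha+1}\ell_\alpha,
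    \end{gather*}
    multiplying out the first two from the left and the last two from the right, and apply the steps
    \eqref{eq:doubling} for $l \le u$ to each. Every gate used has range $\omega$ or source
    $\alpha$. We name the four resulting generators by their values $\iota_{\omega,\alpha+4}$,
    $\iota_{\omega,\alpha+3}$, $\iota_{\alpha+4,\alpha}$ and $\iota_{\alpha+3,\alpha}$. The
    \emph{door} $\delta_h : \alpha+4 \to \alpha+3$ is a generator with value $D$, satisfying
    \begin{equation}\label{eq:door}
        \iota_{\omega,\alpha+3}\,\delta_h = D\,\iota_{\omega,\alpha+4}
        \quad\text{and}\quad
        \delta_h\,\iota_{\alpha+4,\alpha} = \iota_{\alpha+3,\alpha}\,D.
    \end{equation}

\item\label{it:payload} Using gates as in \eqref{eq:doubling}, build $P := \sum_j\ket{0,j}\bra{0,j}$
    and $S := \sum_j\ket{j,0}\bra{0,j}$ at $7$, and $P' := \sum_{i,j}\ket{i,j}\bra{i,j}$ at $14$.
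    Add gates for $J_1p_0$, for $J_2S$, and for $C' := b_{u+1}C$ at $14$. There are generators $X_1
    : 0 \to 7$ and $X_2 : 7 \to 14$ with values
    \begin{equation}\label{eq:values}
        \sum_j \ket{0,j}\bra{0} \otimes x_j
        \quad\text{and}\quad
        \sum_{i,j} \ket{i,j}\bra{0,j} \otimes x_i.
    \end{equation}
    They satisfy
    \begin{gather*}
        PX_1 = X_1 = X_1p_0, \qquad P'X_2 = X_2 = X_2P,\\
        b_lX_2 = X_2b_l \quad\text{and}\quad b_l^*X_2 = X_2b_l^* \qquad (v < l \le 2v),\\
        p_7X_1 = J_1p_0, \qquad X_2(J_1p_0) = (J_2S)X_1.
    \end{gather*}

\item\label{it:check} Finally, there is a gate $X_3 := C'X_2$, and the relation $X_3X_1 = 0$.
\end{enumerate}
\end{dfn}

For $h \in \{1,2\}$, we call $\{7h-6, \dots, 7h-1\}$ the \emph{$h$th corridor}, and write $W_h$ for
the sum of the corresponding $V_j$. A generator \emph{lies in} a corridor if its source and range
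both do.

\begin{rmk}\label{rmk:shape}
The following facts can be read off from the definition.
\begin{enumerate}\renewcommand{\theenumi}{\alph{enumi}}
\item\label{it:slow} Every generator $g : j \to i$ has $i \ge j-1$.
\item\label{it:corridor} Apart from $\delta_h$, the generators that lie in the $h$th corridor have
    explicit values depending only on $v$, and none of them passes between the lower half
    $\{7h-6,7h-5,7h-4\}$ and the upper half $\{7h-3,7h-2,7h-1\}$.
\item\label{it:degree} The values of $X_1$, $X_2$ and $X_3$ have degree at most one. All other
    values have entries in $\KK$.
\item\label{it:relators} The values satisfy every relation except $X_3X_1 = 0$. The value of
    $X_2X_1$ is $\sum_{i,j}\ket{i,j}\bra{0} \otimes x_ix_j$. So the value of $X_3X_1$ maps $V_0$ to
    $V_{14}$, and its entries are $0$ and the polynomials
    \[
        q_\rho := \sum_{i,j} C_{\rho,\,i+2^vj}\; x_ix_j \qquad (0 \le \rho < 4^v).
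    \]
\end{enumerate}
\end{rmk}

\begin{prop}\label{prop:level}
With the notation of Definition~\ref{dfn:presentation}, suppose that $D \ne 0$. Let $A$ be the
algebra presented by $\Pi(\Nn,w,v)$, and let $B$ be the quotient of $\KK\langle x_1, \dots,
x_{2^v-1}\rangle$ by the ideal generated by the $q_\rho$. Then sending each generator to its value
defines an isomorphism $\phi : A \to \End(V) \otimes B$.
\end{prop}
\begin{proof}
The homomorphism $\phi$ exists by Remark~\ref{rmk:shape}(\ref{it:relators}). We construct its
inverse. Index the basis of $V$ by pairs $(j,n)$, where $\ket{n} \in V_j$. The relations
(\ref{it:blocks}) and (\ref{it:links}) give three orthogonal systems of matrix units
$f_{(i,m),(j,n)}$ in $A$, with $i$ and $j$ ranging over $\{0,\dots,3\}$, over $\{4,\dots,10\}$ and
over $\{11,\dots,14\}$. The diagonal units have sum $1$. By Lemma~\ref{lem:table}, each generator in
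(\ref{it:blocks}) and (\ref{it:links}) is the linear combination of these units prescribed by its
value.

Fix $h$, let $\alpha$ and $\omega$ be as in (\ref{it:doors}), and put
\[
    y := p_\omega J_h p_\alpha \quad\text{and}\quad
    d_{mn} := f_{(\alpha,0),(\alpha+3,m)}\,\delta_h\,f_{(\alpha+4,n),(\omega,0)}.
\]
Since $J_h$ intertwines the $b_l$ and the $b_l^*$, we have
\[
    J_h = \sum_n f_{(\omega,n),(\omega,0)}\,y\,f_{(\alpha,0),(\alpha,n)}.
\]
Taking entries in \eqref{eq:door} then gives $yd_{mn} = D_{mn}p_\omega$ and $d_{mn}y =
D_{mn}p_\alpha$. Some $D_{mn}$ is nonzero, so there is $y' \in p_\alpha Ap_\omega$ with $yy' =
p_\omega$ and $y'y = p_\alpha$. It follows that $d_{mn} = D_{mn}y'$ for all $m,n$. Using $y$ and
$y'$ for $h = 1,2$, we join the three systems into one system of matrix units indexed by the basis
of $V$. Every generator other than $X_1$, $X_2$ and $X_3$ is the linear combination of these units
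prescribed by its value, and $\phi$ carries these units to the standard ones.

We may therefore write $A = \End(V) \otimes A'$, where $A'$ is the centraliser of the matrix units.
The first two lines of relations in (\ref{it:payload}) say that
\[
    X_1 = \sum_j\ket{0,j}\bra{0} \otimes z_j \quad\text{and}\quad
    X_2 = \sum_{i,j}\ket{i,j}\bra{0,j} \otimes z_i'
\]
for some $z_j, z_i' \in A'$. The third line says that $z_0 = 1$ and $z_i' = z_i$.
By~(\ref{it:check}), the $z_i$ satisfy the relations $q_\rho = 0$. So $x_i \mapsto z_i$ defines a
homomorphism $\End(V) \otimes B \to A$. Checking on generators shows that it is inverse to $\phi$.
\end{proof}

Proposition~\ref{prop:level} allows $D$ to be any nonzero matrix. We use this freedom as follows.

\begin{dfn}\label{dfn:blocks}
Let $a$ be an $N \times N$ matrix over the free algebra on the generators of $\Pi(\Nn,w,v)$. For
$\Delta \in \End(Q_u)$ and $h \in \{1,2\}$, define $a[h,\Delta] \in \End(\KK^N \otimes W_h)$ by
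substituting $\Delta$ for $\delta_h$, substituting its value for each other generator that lies in
the $h$th corridor, and substituting $0$ for the remaining generators. We say that $\Delta$
\emph{blocks} $a$ if, for $h \in \{1,2\}$ and all $n \ge 0$, the component of $a[h,\Delta]^n$ that
maps
\[
    \KK^N \otimes (V_{7h-2} \oplus V_{7h-1}) \quad\text{to}\quad
    \KK^N \otimes (V_{7h-6} \oplus V_{7h-5})
\]
is zero.
\end{dfn}

\begin{lemma}\label{lem:block}
Let $a$ be as in Definition~\ref{dfn:blocks}, with integer coefficients, and suppose that $N \le
2^{v/4}$. Then $a$ is blocked by an integer matrix $\Delta$ that is nonzero over $\KK$. Given $a$
and $\Pi(\Nn,w,v)$, such a matrix can be found in time polynomial in their lengths and in $2^v$.
\end{lemma}
\begin{proof}
By Remark~\ref{rmk:shape}(\ref{it:corridor}), the operator $a[h,\Delta]$ is block triangular with
respect to the two halves of $W_h$. Its diagonal blocks do not depend on $\Delta$, and its
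off-diagonal block is a linear function of $\Delta$. The same is then true of its powers. So the
conditions in Definition~\ref{dfn:blocks} are homogeneous linear equations in the $16^v$ entries of
$\Delta$, and there are $4N^2$ equations for each $h$ and $n$. We have $\dim W_h = 2 \cdot 4^v + 4
\le 3 \cdot 4^v$, so by the Cayley-Hamilton theorem we need only consider $n < 3N4^v$. This leaves
at most $24N^34^v < 16^v$ equations, which have a nonzero solution.

Writing down the equations does not require $C$ or $D$, and takes polynomial time. So does solving
them by Gaussian elimination (over $\QQ$, see \cite{Edmonds}) and clearing denominators.
\end{proof}

We now link the levels together. Given a machine $\Nn$ and a large integer $v_0$, put $v_k :=
v_0^{4^k}$, let $w_k$ be a binary encoding of $(\Nn,v_0,k)$, and let $\Pi_k := \Pi(\Nn,w_k,v_k)$.
Number the generators of $\Pi_k$ as $x_1, \dots, x_{r_k}$, and let $F_k$ be the free algebra on
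them. Let $n_k$ be the dimension of the space $V$ for $\Pi_k$, and put $N_k := n_0 \cdots n_{k-1}$.
The length of $\Pi_{k+1}$ is $v_k^{O(1)}$. So if $v_0$ is large enough in terms of $\Nn$, then for
every $k$ we have $|w_k| < v_k$, and $\Pi_{k+1}$ has fewer than $2^{v_k}$ generators and fewer than
$2^{v_k}$ relators. The values of the generators of $\Pi_k$, with $x_i$ replaced by $0$ for $i >
r_{k+1}$, then define a unital homomorphism
\[
    \sigma_k : F_k \to M_{n_k}(F_{k+1}).
\]
For a matrix $a$ over $F_j$ and $k \ge j$, write $a^{(k)}$ for the matrix over $F_k$ obtained by
applying $\sigma_j, \dots, \sigma_{k-1}$ entrywise.

Fix a coding of the square matrices over $\ZZ\langle x_1,x_2,\dots\rangle$ by binary numerals, in
which every entry and every monomial is written out in full. Let $a_k$ be the matrix whose code is
the exponent of $2$ in $k+1$. If there is no such matrix, or if it involves a letter outside $F_0$,
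let $a_k := (0)$. Then the size, degree and length of $a_k$ are at most $k+1$, and every square
matrix over $F_0$ with integer coefficients equals $a_k$ for infinitely many $k$.

\begin{dfn}\label{dfn:machine}
Let $\Mm$ be a machine that reads an encoding of a triple $(\Nn,v_0,k)$ followed by one bit, and
does the following.
\begin{itemize}
\item If the bit is $0$, it writes down $\Pi_{k+1}$, and expresses each relator as a linear
    combination of the $x_ix_j$, writing $x_i$ as $x_ix_0$ and $1$ as $x_0x_0$. It outputs a matrix
    $C \in \End(Q_{2v_k})$ for which the polynomials $q_\rho$ are these relators, then the $x_ix_0$
    with $r_{k+1} < i < 2^{v_k}$, and then zeros.
\item If the bit is $1$, it computes $\sigma_0, \dots, \sigma_{k-1}$ by Lemma~\ref{lem:table}, and
    then computes $a_k^{(k)}$. It uses Lemma~\ref{lem:block} to output a nonzero matrix that blocks
    $a_k^{(k)}$.
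\end{itemize}
Its behaviour on inputs for which these instructions do not make sense is irrelevant.
\end{dfn}

This definition is not circular: $\Nn$ is part of the input, and $\Mm$ simulates it only for the
fixed numbers of steps in Definition~\ref{dfn:out}. We now take $\Nn := \Mm$.

\begin{lemma}\label{lem:time}
Let $\Nn = \Mm$. If $v_0$ is sufficiently large, then for every $k$ the matrices $C$ and $D$ of
$\Pi_k$ are the two matrices described in Definition~\ref{dfn:machine}.
\end{lemma}
\begin{proof}
Put $v := v_k$. All implied constants depend only on $\Mm$ and $\KK$, and not on $v_0$ or $k$. It
suffices to show that $\Mm$ carries out its instructions on $w_k0$ and $w_k1$ in time $2^{O(v)}$.
For then, if $v_0$ is large, it halts within $2^{v^3-1}$ steps, and the entries of its output have
fewer than $2^{v^2}$ digits. The bound is clear for $w_k0$.

For $w_k1$, note that $n_j \le 2^{3v_j^3}$. Since $v_0 \ge 48$, for $k \ge 1$ we have $N_k \le
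2^{6v_{k-1}^3} \le 2^{v/8}$, and $N_0 = 1$. Also $k+1 \le \log_2 v \le 2^{v/8}$. So $a_k^{(k)}$ has
size at most $2^{v/4}$, as Lemma~\ref{lem:block} requires. For $j < k$ we have $v_j^3 \le v$, so
$\sigma_j$ is computed in time $2^{O(v)}$. Each $a_k^{(j)}$ with $j \le k$ has degree at most
$\log_2v$ in $v^{O(1)}$ letters, so it has $2^{O(v)}$ coefficients. Passing from $j$ to $j+1$
increases the greatest number of digits of a coefficient by at most $2^{O(v)}$. So $a_k^{(k)}$ is
computed in time $2^{O(v)}$, and by Lemma~\ref{lem:block} so is the output.
\end{proof}

\begin{notation}\label{ntn:R}
From now on $\Nn = \Mm$, and $v_0$ is fixed as in Lemma~\ref{lem:time}. Let $I_k$ be the ideal of
$F_k$ generated by the relators of $\Pi_k$, let $R_k := F_k/I_k$, and let $R := R_0$. Let $G$ be the
tail-equivalence groupoid for sets $B_k$ of size $n_k$. Finally, let $F_\infty$ be the direct limit
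of the algebras $M_{N_k}(F_k)$ under the $\sigma_k$, and let $I \subseteq F_\infty$ be the union of
the images of the $M_{N_k}(I_k)$.
\end{notation}

\begin{theorem}\label{thm:construction}
Let $R$, $R_k$, $G$, $F_\infty$ and $I$ be as in Notation~\ref{ntn:R}. Each $\sigma_k$ induces an
isomorphism $R_k \cong M_{n_k}(R_{k+1})$. The set $I$ is an ideal with $I^2 = 0$ and $F_\infty/I
\cong R$. The finitely presented algebra $R$ contains $A(G)$ as a unital subalgebra, and in
particular is infinite-dimensional.
\end{theorem}

The main point is that $R$ is not the zero algebra. For this we need a lemma.

\begin{lemma}\label{lem:contract}
Retain Notation~\ref{ntn:R}.
\begin{enumerate}
\item\label{it:degree two} If $a$ is a matrix over $F_j$, then $a^{(k)}$ has degree at most two for
    all large $k$.
\item\label{it:corner} If $y$ is a square matrix over $I_j$, then $y^{(k+1)} = e_+y^{(k+1)}e_-$ for
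    all large $k$. Here $e_+$ and $e_-$ are the orthogonal idempotents $1 \otimes
    \sigma_k(e_{12}+e_{13}+e_{14})$ and $1 \otimes \sigma_k(e_0+e_1+e_2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The degree of the value of a word is at most the number of its letters that belong to
$\{X_1,X_2,X_3\}$. A product of three such letters has value $0$, because their sources and ranges
cannot match. So $\sigma_k$ never increases degree, and it lowers every degree greater than two.
This proves~(\ref{it:degree two}).

For (\ref{it:corner}), we may assume that $y = a\rho b$, where $a$ and $b$ are matrices over $F_j$
and $\rho$ is a relator times the identity matrix. By Remark~\ref{rmk:shape}(\ref{it:relators}) and
Lemma~\ref{lem:time}, the map $\sigma_k$ sends each relator of $\Pi_k$ to a matrix from $V_0$ to
$V_{14}$ whose nonzero entries are relators of $\Pi_{k+1}$. By induction, for every $k \ge j$ we
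have
\[
    \rho^{(k+1)} = (1 \otimes \sigma_k(e_{14}))\,\rho^{(k+1)}\,(1 \otimes \sigma_k(e_0)).
\]
Take $k$ so large that $a^{(k)}$ and $b^{(k)}$ have degree at most two. By
Remark~\ref{rmk:shape}(\ref{it:slow}), a word of length at most two with nonzero value and source
$14$ has range at least $12$, and one with range $0$ has source at most $2$. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
By Lemma~\ref{lem:time}, Proposition~\ref{prop:level} applies to $\Pi_k$ with $B = R_{k+1}$. This
gives the first assertion, and shows that $\sigma_k(I_k) \subseteq M_{n_k}(I_{k+1})$. Hence $I$ is
an ideal, and $F_\infty/I = \varinjlim M_{N_k}(R_k) \cong R$. Applying
Lemma~\ref{lem:contract}(\ref{it:corner}) to two elements of $I$ at once gives $I^2 = 0$. The
algebra $F_\infty$ is a direct limit of nonzero algebras under unital maps, so it is nonzero. Thus
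$1 \notin I$ and $R \ne 0$. So every $R_k$ is nonzero, and the subalgebras $M_{N_k}(\KK) \subseteq
M_{N_k}(R_k) \cong R$ have union isomorphic to $A(G)$.
\end{proof}

\section{\texorpdfstring{$R$}{R} is algebraic}\label{sec:algebraic}

The generators $X_1$, $X_2$ and $X_3$ each move upwards across a corridor, and the only way back is
through a door. We show that a matrix that is blocked by the doors becomes block triangular at the
next level, with diagonal blocks defined over $\KK$.

\begin{prop}\label{prop:algebraic}
Let $R$ be the algebra of Notation~\ref{ntn:R}. For every $d \ge 1$, the algebra $M_d(R)$ is
algebraic over $\KK$.
\end{prop}
\begin{proof}
Fix an element of $M_d(R)$. After multiplying by a nonzero integer if $\KK = \QQ$, we may represent
it by a matrix $a$ over $F_0$ with integer coefficients. By
Lemma~\ref{lem:contract}(\ref{it:degree two}), there exists $k$ such that $a = a_k$ and $a^{(k)}$
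has degree at most two. We use the notation of Definition~\ref{dfn:presentation} for $\Pi_k$, and
put $N := dN_k$. By Lemma~\ref{lem:time}, the matrix $D$ blocks $a^{(k)}$. Replacing $1$ by $\sum_j
e_j$ in the constant term of $a^{(k)}$ changes neither $a^{(k+1)}$ nor $a^{(k)}[h,D]$. Doing so, we
obtain an expression
\begin{equation}\label{eq:expand}
    a^{(k+1)} = \sum_m A_m \otimes \sigma_k(m),
\end{equation}
where $A_m \in M_N(\KK)$, and $m$ ranges over the words of length one or two in which sources and
ranges match. We say that $m$ \emph{visits} the sources and ranges of its letters.

Let $E_i := \KK^N \otimes \bigoplus_{j \ge i}V_j$. For $h \in \{1,2\}$, let $Y_h'$ be the smallest
$a^{(k)}[h,D]$-invariant subspace of $\KK^N \otimes W_h$ that contains $\KK^N \otimes (V_{7h-2}
\oplus V_{7h-1})$, and let $Y_h := Y_h' \oplus E_{7h}$. Because $D$ blocks $a^{(k)}$, we have
\begin{equation}\label{eq:sandwich}
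    E_{7h-2} \subseteq Y_h \subseteq E_{7h-4}.
\end{equation}
In particular, $Y_2 \subseteq Y_1$.

Fix $h$. Each word $m$ in \eqref{eq:expand} is of at least one of the following kinds.
\begin{enumerate}\renewcommand{\theenumi}{\roman{enumi}}
\item\label{it:high} It visits an index $j \ge 7h$. By Remark~\ref{rmk:shape}(\ref{it:slow}), its
    range is then at least $7h-2$. By \eqref{eq:sandwich}, the corresponding term has image in $Y_h
    \otimes F_{k+1}$.
\item\label{it:low} It visits an index $j \le 7h-7$. Its source is then at most $7h-5$. By
    \eqref{eq:sandwich}, the corresponding term annihilates $Y_h \otimes F_{k+1}$.
\item All its letters lie in the $h$th corridor. The sum of all such terms acts as $a^{(k)}[h,D]$ on
    $\KK^N \otimes W_h$ and as zero on $E_{7h}$, so it preserves $Y_h$.
\end{enumerate}
Thus $a^{(k+1)}$ preserves the flag
\[
    0 \subseteq Y_2 \otimes F_{k+1} \subseteq Y_1 \otimes F_{k+1} \subseteq E_0 \otimes F_{k+1}.
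\]

A word containing $X_1$, $X_2$ or $X_3$ is of both kinds (\ref{it:high}) and (\ref{it:low}) for some
$h$. The corresponding term therefore preserves the flag and induces zero on each of its three
successive quotients. All other terms have entries in $\KK$. So in a $\KK$-basis of $E_0$ adapted to
$Y_2 \subseteq Y_1$, the matrix $a^{(k+1)}$ is block triangular and its three diagonal blocks have
entries in $\KK$. If $\chi$ is the product of their characteristic polynomials, then
$\chi(a^{(k+1)})^3 = 0$. By Theorem~\ref{thm:construction}, we have $\chi(a)^3 = 0$ in $M_d(R)$.
\end{proof}

\section{The uniqueness theorem}\label{sec:uniqueness}

Under the isomorphism $R \cong M_{N_k}(R_k)$, formula \eqref{eq:cutdown} holds for every $f \in R$,
but with coefficients $f_{\mu\nu}$ in $R_k$ rather than in $\KK$. By Lemma~\ref{lem:contract}, these
coefficients have degree at most two once the cylinder sets are small enough. This suffices to reach
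the conclusion of \cite[Theorem~5.1]{CFST}.

\begin{theorem}\label{thm:uniqueness}
Let $R$ and $G$ be as in Notation~\ref{ntn:R}, and let $\pi$ be a homomorphism from $R$ to a
$\KK$-algebra. If $\ker\pi \ne \{0\}$, then $\pi(1_{Z(\mu)}) = 0$ for some cylinder set $Z(\mu)$.
\end{theorem}

We first deal with elements of low degree. Write $L_k$ for the span of $1$ and the generators in
$R_k$, and $L_k^2$ for the span of the products of two elements of $L_k$.

\begin{lemma}\label{lem:low degree}
For every $k$, and every proper ideal $\mathfrak a$ of $R_k$, we have $\mathfrak a \cap L_k^2 =
\{0\}$.
\end{lemma}
\begin{proof}
Identify $R_k$ with $M_{n_k}(R_{k+1})$, so that $\mathfrak a = M_{n_k}(\mathfrak b)$ for a proper
ideal $\mathfrak b$ of $R_{k+1}$. By Theorem~\ref{thm:construction}, the nonzero algebra
$R_{k+1}/\mathfrak b$ contains arbitrarily large matrix algebras, so it is infinite-dimensional. The
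generator $e_0$ of $\Pi_{k+1}$ is $x_m$ for some $m \ge 1$. It is a nonscalar element of the
subalgebra $M_{n_{k+1}}(\KK)$, which meets $\mathfrak b$ trivially. So $x_m \notin \KK + \mathfrak
b$.

First suppose that $a \in \mathfrak a \cap L_k$. Then
\[
    a = a' + c_1X_1 + (c_2 + c_3C')X_2
\]
for some $a' \in M_{n_k}(\KK)$ and $c_i \in \KK$. The last two terms have different sources, so all
the entries of each belong to $\KK + \mathfrak b$. Since $x_m$ is an entry of $X_1$, we have $c_1 =
0$. We have $Cb_{u+1} = 0$, and hence $(C')^2 = 0$. So if $c_2 \ne 0$, then $c_2 + c_3C'$ is
invertible in $M_{n_k}(\KK)$, and the entries of $X_2$ belong to $\KK + \mathfrak b$. Since $x_m$ is
one of them, we must have $c_2 = 0$. Finally, the sums $\sum_i C_{\rho,\,i+2^vj}\,x_i$ are entries
of $C'X_2$. Taking $j = m$, and taking $\rho$ with $q_\rho = x_mx_m - x_mx_0$, we see that $x_m$ is
an entry of $C'X_2$. So $c_3 = 0$. Thus $a \in M_{n_k}(\KK) \cap \mathfrak a = \{0\}$.

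Now suppose that $a \in \mathfrak a \cap L_k^2$. The only words of length two whose values can have
degree two are $X_2X_1$ and $X_3X_1$, and the latter is zero in $R_k$. So $a = cX_2X_1 + a'$, where
$c \in \KK$ and $a'$ has entries in $L_{k+1}$. Every product $x_ix_j$ is an entry of $X_2X_1$. If $c
\ne 0$, it follows that $L_{k+1}^2 \subseteq L_{k+1} + \mathfrak b$, and then $R_{k+1}/\mathfrak b$
is finite-dimensional, a contradiction. So $c = 0$, and the entries of $a$ belong to $\mathfrak b
\cap L_{k+1}$. This is $\{0\}$ by the preceding paragraph applied at level $k+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniqueness}]
Suppose that $\pi(1_{Z(\mu)}) \ne 0$ for all $\mu$, and fix $f \in \ker\pi$. By
Lemma~\ref{lem:contract}(\ref{it:degree two}), there exists $k$ such that the entries $f_{\mu\nu}$
of $f \in M_{N_k}(R_k)$ belong to $L_k^2$. For $\mu$ of length $k$, the set
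\[
    \mathfrak a_\mu := \{z \in R_k : \pi(z\,1_{Z(\mu)}) = 0\}
\]
is a proper ideal of $R_k$. By \eqref{eq:cutdown}, it contains $f_{\mu\nu}$ for every $\nu$. So
Lemma~\ref{lem:low degree} gives $f = 0$.
\end{proof}

\begin{cor}\label{cor:simple}
The algebra $R$ of Notation~\ref{ntn:R} is simple and has centre $\KK$. Consequently, over every
field that is algebraic over its prime field, there is an infinite-dimensional, finitely presented,
central simple, algebraic algebra.
\end{cor}
\begin{proof}
By Theorem~\ref{thm:uniqueness}, a nonzero ideal of $R$ contains some $1_{Z(\mu)}$. Since $A(G)$ is
simple, the ideal contains $1$.

Let $z \in R$ be central. Its image in $M_{N_k}(R_k)$ is $z_k$ times the identity matrix for some
$z_k \in R_k$, and $z_k \in L_k^2$ for large $k$. A word of length at most two with nonzero value
that contains one of the $X_i$ has range greater than its source, by
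Remark~\ref{rmk:shape}(\ref{it:slow}). So the diagonal entries of $z_k \in M_{n_k}(R_{k+1})$ belong
to $\KK$. That is, $z_{k+1} \in \KK$, and hence $z \in \KK$.

If $\KK'$ is algebraic over $\KK$, then $\KK' \otimes R$ is infinite-dimensional, finitely presented
and central simple over $\KK'$. Each of its elements belongs to $\KK'' \otimes R$ for a subfield
$\KK''$ of some finite degree $d$ over $\KK$. This subalgebra embeds in $M_d(R)$, so
Proposition~\ref{prop:algebraic} applies.
\end{proof}

\section{The groups \texorpdfstring{$\GL_n(R)$}{GLn(R)}}\label{sec:groups}

\begin{theorem}\label{thm:group}
Let $\KK = \FF_2$, let $R$ be the algebra of Notation~\ref{ntn:R}, and let $n \ge 4$. Then
$\GL_n(R)$ is an infinite, finitely presented, simple group in which every element has finite order.
It has property~(T) and contains a copy of every finite group.
\end{theorem}

For a ring $A$, write $E_n(A)$ for the group generated by the elementary matrices, $\St_n(A)$ for
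the Steinberg group, and $K_2(n,A)$ for the kernel of the surjection $\St_n(A) \to E_n(A)$. We use
the following known results.
\begin{enumerate}\renewcommand{\theenumi}{K\arabic{enumi}}
\item\label{it:KM} If $A$ is a finitely presented ring and $n \ge 4$, then $\St_n(A)$ is finitely
    presented \cite[Theorem~3]{KM}.
\item\label{it:Ara} If for every $a \in A$ there exists $m$ with $a^m \in a^{m+1}A$, then $A$ has
    stable rank one \cite{Ara}.
\item\label{it:stability} If $A$ has stable rank one and $n \ge 3$, then $E_n(A)$ is the kernel of
    $\GL_n(A) \to K_1(A)$ \cite{Vaserstein}, and $K_2(n,A) \to K_2(A)$ is injective \cite{vdK}.
\item\label{it:Bass} If $A$ has stable rank one, $n \ge 3$, and $H$ is a normal subgroup of
    $\GL_n(A)$, then there is an ideal $\mathfrak q$ of $A$ such that $H$ contains the elementary
    matrices with off-diagonal entry in $\mathfrak q$, and the image of $H$ in $\GL_n(A/\mathfrak
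    q)$ is central \cite[\S4]{Bass}.
\item\label{it:Gersten} If $F$ is a free algebra over a field $\KK$, then $K_i(F) \cong K_i(\KK)$
    \cite{Gersten}. Also $K_1(\FF_2) = K_2(\FF_2) = 0$ \cite[\S9]{Milnor}.
\item\label{it:EJ} If $A$ is a finitely generated ring and $n \ge 3$, then $E_n(A)$ has property~(T)
    \cite{EJ}.
\end{enumerate}

A priori, $\St_n(R)$ might have an infinitely generated centre. The next lemma allows us to rule this
out.

\begin{lemma}\label{lem:K}
Let $\KK = \FF_2$, and let $R$ be the algebra of Notation~\ref{ntn:R}. Then $K_1(R) = K_2(R) = 0$.
\end{lemma}
\begin{proof}
The functors $K_1$ and $K_2$ are Morita invariant and commute with direct limits. So
(\ref{it:Gersten}) gives $K_1(F_\infty) = K_2(F_\infty) = 0$. Since $R \cong F_\infty/I$ and $I^2 =
0$, invertible matrices over $R$ lift to invertible matrices over $F_\infty$. Hence $K_1(R) = 0$.

By \cite[Theorem~6.2]{Milnor}, there is an exact sequence
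\[
    K_2(F_\infty) \to K_2(R) \to K_1(F_\infty,I).
\]
The last group is the quotient of the group of invertible matrices $1+y$, where $y$ has entries in
$I$, by the normal subgroup of the stable elementary group generated by the elementary matrices with
off-diagonal entry in $I$. It suffices to show that this quotient is trivial. Given $y \in M_d(I)$,
Lemma~\ref{lem:contract}(\ref{it:corner}) provides $e \in M_d(F_\infty)$, namely $e = e_+$, such
that $ey = y$ and $ye = 0$. Then
\[
    \begin{pmatrix} 1 & e\\ 0 & 1\end{pmatrix}
    \begin{pmatrix} 1 & 0\\ y & 1\end{pmatrix}
    \begin{pmatrix} 1 & -e\\ 0 & 1\end{pmatrix}
    \begin{pmatrix} 1 & 0\\ -y & 1\end{pmatrix}
    = \begin{pmatrix} 1+y & 0\\ 0 & 1\end{pmatrix},
\]
so the class of $1+y$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
By Proposition~\ref{prop:algebraic}, each element of $M_n(R)$ generates a finite ring. So each
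element of $\GL_n(R)$ has finite order. By Theorem~\ref{thm:construction}, the group $\GL_n(R)$
contains $\GL_{nN_k}(\FF_2)$ for all $k$. So it is infinite and contains every finite group.

Each element of $R$ also generates a finite ring, so $R$ has stable rank one by~(\ref{it:Ara}).
Lemma~\ref{lem:K} and (\ref{it:stability}) now give
\[
    \GL_n(R) = E_n(R) \cong \St_n(R).
\]
A finitely presented $\FF_2$-algebra is a finitely presented ring. So this group is finitely
presented by~(\ref{it:KM}), and it has property~(T) by~(\ref{it:EJ}).

Let $H$ be a normal subgroup of $\GL_n(R)$, and let $\mathfrak q$ be as in~(\ref{it:Bass}). By
Corollary~\ref{cor:simple}, either $\mathfrak q = R$ or $\mathfrak q = \{0\}$. In the first case $H$
contains $E_n(R) = \GL_n(R)$. In the second, $H$ is central, so it consists of scalar matrices whose
diagonal entry is a central unit of $R$. The centre of $R$ is $\FF_2$, so $H$ is trivial.
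\end{proof}

\begin{rmk}
The groups in Theorem~\ref{thm:group} have elements of every finite order, so they say nothing about
finitely presented groups of bounded exponent. Also, we treat the elements of $R$ one at a time, and
make no claim about algebras over uncountable fields.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{Ara} P. Ara, \emph{Strongly $\pi$-regular rings have stable range one}, Proc. Amer. Math.
Soc. \textbf{124} (1996), 3293--3298.

\bibitem{Bass} H. Bass, \emph{$K$-theory and stable algebra}, Publ. Math. Inst. Hautes \'Etudes Sci.
\textbf{22} (1964), 5--60.

\bibitem{BSS} J.P. Bell, L.W. Small and A. Smoktunowicz, \emph{Primitive algebraic algebras of
polynomially bounded growth}, arXiv:1011.4133.

\bibitem{CFST} L.O. Clark, C. Farthing, A. Sims and M. Tomforde, \emph{A groupoid generalisation of
Leavitt path algebras}, Semigroup Forum \textbf{89} (2014), 501--517.

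\bibitem{Cook} S.A. Cook, \emph{The complexity of theorem-proving procedures}, Proc. 3rd ACM
Symposium on Theory of Computing (1971), 151--158.

\bibitem{DRS} B. Durand, A. Romashchenko and A. Shen, \emph{Fixed-point tile sets and their
applications}, J. Comput. System Sci. \textbf{78} (2012), 731--764.

\bibitem{Edmonds} J. Edmonds, \emph{Systems of distinct representatives and linear algebra}, J. Res.
Nat. Bur. Standards \textbf{71B} (1967), 241--245.

\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain, \emph{Property (T) for noncommutative universal
lattices}, Invent. Math. \textbf{179} (2010), 303--347.

\bibitem{Gacs} P. G\'acs, \emph{Reliable computation with cellular automata}, J. Comput. System Sci.
\textbf{32} (1986), 15--78.

\bibitem{Gersten} S.M. Gersten, \emph{$K$-theory of free rings}, Comm. Algebra \textbf{1} (1974),
39--64.

\bibitem{Golod} E.S. Golod, \emph{On nil-algebras and finitely approximable $p$-groups}, Izv. Akad.
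Nauk SSSR Ser. Mat. \textbf{28} (1964), 273--276.

\bibitem{IK} I. Ivanov-Pogodaev and A. Kanel-Belov, \emph{Construction of infinite finitely
presented nilsemigroup}, arXiv:1412.5221.

\bibitem{MIP} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, \emph{$\mathrm{MIP}^* =
\mathrm{RE}$}, arXiv:2001.04383.

\bibitem{vdK} W. van der Kallen, \emph{Injective stability for $K_2$}, Ann. Sci. \'Ecole Norm. Sup.
(4) \textbf{9} (1976), 503--515.

\bibitem{Khanh} H.V. Khanh, \emph{General linear and Steinberg groups over the Leavitt algebra
$L_{\FF_2}(1,2)$}, arXiv:2609.08428.

\bibitem{KM} S. Krsti\'c and J. McCool, \emph{Presenting $\GL_n(k\langle T\rangle)$}, J. Pure Appl.
Algebra \textbf{141} (1999), 175--183.

\bibitem{LS} T.H. Lenagan and A. Smoktunowicz, \emph{An infinite dimensional affine nil algebra with
finite Gelfand-Kirillov dimension}, J. Amer. Math. Soc. \textbf{20} (2007), 989--1001.

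\bibitem{Milnor} J. Milnor, \emph{Introduction to algebraic $K$-theory}, Annals of Mathematics
Studies, vol.~72, Princeton University Press, 1971.

\bibitem{Nekrashevych} V. Nekrashevych, \emph{Palindromic subshifts and simple periodic groups of
intermediate growth}, Ann. of Math. (2) \textbf{187} (2018), 667--719.

\bibitem{Olshanskii} A.Yu. Ol'shanskii, \emph{Geometry of defining relations in groups}, Kluwer,
Dordrecht, 1991.

\bibitem{OpenAIKurosh} OpenAI, \emph{A counterexample to Kurosh's division-ring problem}, preprint,
23 September 2026, \url{https://github.com/openai/math}.

\bibitem{OpenAIPeriodic} OpenAI, \emph{An infinite finitely presented periodic group}, preprint, 23
September 2026, \url{https://github.com/openai/math}.

\bibitem{Steinberg} B. Steinberg, \emph{A groupoid approach to discrete inverse semigroup algebras},
Adv. Math. \textbf{223} (2010), 689--727.

\bibitem{Vaserstein} L.N. Vaserstein, \emph{On the stabilization of the general linear group over a
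ring}, Math. USSR-Sb. \textbf{8} (1969), 383--400.

\end{thebibliography}

\end{document}
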